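\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Symmetry breaking for H\'enon's stellar systems\\ with nearly circular orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spherical steady states
\[
f_\alpha=c\,(E_0-E)_+^k\,L^\alpha
\]
of the gravitational Vlasov--Poisson system as $\alpha\to+\infty$. They are known to be stable under spherically symmetric perturbations. We prove that, for $\alpha$ large, they have oscillating growing modes in any prescribed spherical harmonic degree $\ell\ge1$, and we compute the limits of the exponents. The case $\ell=2$ is the quadrupole instability found numerically by Barnes, Goodman and Hut. For $k>1$ we also prove that the nonlinear flow breaks the spherical symmetry.
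\end{abstract}

\section{Introduction}

Fix $k>0$. We are concerned with the gravitational Vlasov--Poisson system
\begin{equation}\label{VP}
\de_tf+v\cdot\nabla_xf-\nabla U_{\rho_f}\cdot\nabla_vf=0,\qquad
\rho_f=\int_{\R^3}f\,dv,\qquad U_\rho=-\frac1{4\pi|x|}*\rho,
\end{equation}
and with its spherically symmetric steady states
\begin{equation}\label{poly}
f_\alpha=F(E,L)=c\,(E_0-E)_+^k\,L^\alpha,\qquad E=\tfrac12|v|^2+U(|x|),\qquad L=|x\times v|.
\end{equation}
Here $\alpha,c>0$, $E_0<0$, and $U$, $\rho$ denote the potential and the density of $f_\alpha$. These are the \emph{generalized polytropes} examined by H\'enon in \cite{H}. An integration in $v$ shows that $y=E_0-U$ solves the H\'enon equation
\begin{equation}\label{henon}
-\Delta y=\rho=c'|x|^\alpha y_+^p,\qquad p=k+\frac{\alpha+3}2 .
\end{equation}
If $2k<3\alpha+7$ there is a compactly supported steady state \eqref{poly}, unique up to the scalings $f\mapsto a^2bf(ax,bv)$; see \cite{BFH}. We fix the scaling by requiring
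\begin{equation}\label{norm}
\max_{r>0}\,2r^2y(r)=2y(1)=1 .
\end{equation}
Then $U'(1)=1$, so that the circular orbit of radius $1$ has angular velocity $1$. The larger $\alpha$ is, the more nearly circular the orbits are.

Spherical perturbations cannot destabilize $f_\alpha$. At the linear level this goes back to Antonov \cite{A} and to Doremus, Baumann and Feix \cite{DBF}. After the nonlinear results of Wolansky \cite{W} and of Guo and Rein \cite{GR}, the following theorem was proved in \cite{LMR1} (see also \cite[Theorem 1.1]{LMR2}). We state it only for the models \eqref{poly}.

\begin{theorem}[Lemou, M\'ehats, Rapha\"el]\label{lmr}
For all $M,\theta>0$ there is $\delta>0$ with this property. If $0\le f(0)\in C^1_c(\R^6)$ is spherically symmetric, $\|f(0)-f_\alpha\|_{L^1}\le\delta$, $\|f(0)\|_\infty\le\|f_\alpha\|_\infty+M$, and the total energies of $f(0)$ and $f_\alpha$ differ by at most $\delta$, then $\|(1+|v|^2)(f(t)-f_\alpha)\|_{L^1}\le\theta$ for all $t\ge0$.
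\end{theorem}

For isotropic models, such as \eqref{poly} with $\alpha=0$, stability up to translations holds under all perturbations \cite{LMR2}. That paper lists the behavior of anisotropic models under non--spherical perturbations as an open problem.

On the tangentially anisotropic side, the question dates from the simulations of Barnes, Goodman and Hut \cite{B,BGH}. They found that H\'enon's models with nearly circular orbits develop quadrupole oscillations. This ``circular orbit instability'' was studied further, by formal and numerical methods, by Palmer, Papaloizou and Allen \cite{PPA} and more recently in \cite{BRHH}. It is much less understood than the radial orbit instability, which concerns the opposite anisotropy, and we know of no proof that it occurs. The rigorous criterion of Guo and Lin \cite{GL} deals with isotropic models or with spherical perturbations. It finds real exponents by following the spectrum of a self--adjoint operator, and so does not detect oscillating modes.

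\medskip

In this paper we prove the circular orbit instability for all large $\alpha$. We borrow the strategy used by Secchi and Serra \cite{SS}, following Smets, Su and Willem \cite{SSW}, to break the symmetry of maximizers of a Trudinger--Moser functional with weight $|x|^\alpha$. They remove the weight by the substitution
\begin{equation}\label{eps}
|x|=t^{\ep},\qquad \ep=\frac2{\alpha+2},
\end{equation}
and find the limit profile of the radial solution. They then test the second variation on an angular harmonic times a function built from the solution, so that the leading terms cancel and the profile decides the next order. Our first result identifies the profile for \eqref{henon}.

\begin{theorem}\label{profile}
As $\alpha\to+\infty$,
\[
\frac1\ep\log\bigl(2y(t^\ep)\bigr)\to\log\frac4{(1+t^2)^2}\quad\text{in }C^2_{\rm loc}(0,\infty),
\]
and $\rho\,dx$ converges weakly to twice the area measure of the unit sphere.
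\end{theorem}

The limit is the radial solution of $-\Delta u=2e^u$ in $\R^2$; in the variable $\log t$ it describes Spitzer's isothermal sheet \cite{Sp}.

Let $Y$ be a nonzero spherical harmonic of degree $\ell\ge1$. We denote by $\Sigma_\ell(\alpha)$ the set of $\lambda$ with $\re\lambda>0$ for which the linearized system
\begin{equation}\label{lin}
\lambda g+v\cdot\nabla_xg-\nabla U\cdot\nabla_vg=\nabla\phi\cdot\nabla_vf_\alpha,\qquad\Delta\phi=\rho_g
\end{equation}
has a distributional solution with $g\in L^1(\R^6)$ and $0\ne\phi=\varphi(|x|)Y(x/|x|)\in\dot H^1(\R^3)$. We call $e^{\lambda t}g$ a \emph{growing mode of degree $\ell$}. Write the Legendre polynomial as
\[
P_\ell(\cos\theta)=\sum_mc_me^{im\theta},\qquad c_{2n-\ell}=4^{-\ell}\binom{2n}n\binom{2\ell-2n}{\ell-n},\quad 0\le n\le\ell,
\]
where $m$ runs through $-\ell,-\ell+2,\dots,\ell$, and set
\begin{equation}\label{disp}
a(\lambda)=\sum_{m\neq0}\frac{c_mm^2}{\lambda^2+m^2},\qquad
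\cD_\ell(\lambda)=\bigl(2\lambda^2-\ell^2+\ell+3\bigr)\bigl(2\ell+1+2\lambda a'(\lambda)\bigr)-\bigl(1-4a(\lambda)\bigr)^2 .
\end{equation}
Our main results are the next two theorems.

\begin{theorem}\label{main}
Let $k>0$ and $\ell\ge1$.
\begin{itemize}
\item[(i)] In the half--plane $\re\lambda>0$, the set $\Sigma_\ell(\alpha)$ converges to the zero set of $\cD_\ell$ as $\alpha\to+\infty$. That is, each neighborhood of a zero meets $\Sigma_\ell(\alpha)$ for all large $\alpha$, and each compact set containing no zero is disjoint from $\Sigma_\ell(\alpha)$ for all large $\alpha$.
\item[(ii)] In this half--plane $\cD_\ell$ has exactly $\lceil\ell/2\rceil$ conjugate pairs of non--real zeros, counted with multiplicity. It has one real zero if $\ell\ge3$, and none if $\ell\le2$.
\end{itemize}
In particular $f_\alpha$ has oscillating growing modes of degree $\ell$ for all $\alpha\ge\alpha_0(k,\ell)$.
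\end{theorem}

The limiting exponents of the quadrupole mode solve $5\lambda^6+30\lambda^4+102\lambda^2+8=0$, so that $\lambda\approx0.87\pm1.93\,i$. There is also a lopsided mode, $\ell=1$, with $\lambda^2\to-1\pm i\sqrt2$.

\begin{theorem}\label{nonlin}
Let $k>1$ and let $\alpha$ be large. There are $\theta>0$, classical solutions $f_n\ge0$ of \eqref{VP} and times $t_n>0$ such that the data $f_n(0)\in C^1_c(\R^6)$ are equimeasurable with $f_\alpha$, are supported in a fixed compact set and converge uniformly to $f_\alpha$, while
\[
\|\rho_{f_n}(t_n)-\varrho\|_{L^1(\R^3)}\ge\theta
\]
for every $\varrho\in L^1(\R^3)$ which is spherically symmetric about some point.
\end{theorem}

Formal stability analyses of systems made of exactly circular orbits can be found in the astrophysical literature (see \cite{FP,BGH}), and we claim no priority for \eqref{disp} as a formal relation for an infinitely thin shell. What has to be proved is that it governs true steady states. The limit is singular: the stars cross a shell of thickness $\ep$ with frequency $\ep^{-1/2}$, and the instability appears only after terms of size $1/\ep$ have cancelled. Our proof gives no numerical value for $\alpha_0$.

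\medskip

Section 2 contains the proof of Theorem \ref{profile} and its counterpart in phase space. In Section 3 we estimate the linearized problem. Theorems \ref{main} and \ref{nonlin} are proved in Sections 4 and 5.

\section{Asymptotic behavior of the spherical models}

Throughout, $\ep$ is given by \eqref{eps} and is small. In Sections 2--4 we write $f$ for $f_\alpha$, and constants do not depend on $\ep$. We put $r=|x|=e^{\ep s}$, so that $s=\log t$, and on the interval where $y>0$ we define $V(s)$ by
\[
2r^2y(r)=e^{-\ep V(s)} .
\]
By \eqref{norm}, $V\ge V(0)=0$.

\begin{proposition}\label{prof}
We have $V(s)\ge|s|-1$ and $0\le r^2U'(r)\le C\min\{1,r^{1/\ep}\}$. As $\ep\to0$,
\[
V\to2\log\cosh s\ \text{ in }C^2_{\rm loc}(\R),\qquad r^2U'(r)\to1+\tanh s\ \text{ uniformly in }s\in\R .
\]
Moreover
\begin{equation}\label{limits}
\int_0^\infty r^2\rho\,dr\to2,\qquad\int_0^\infty r^2\rho\,U'\,dr\to2,\qquad U'\to2r^{-2}\mathbf 1_{\{r>1\}}\ \text{ in }L^2(0,\infty).
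\end{equation}
\end{proposition}

\begin{proof}
Let $\xi=rU'/y$, $N=\ep r^2\rho/y$ and $\nu=\ep(p-1)=1+\ep(k-\frac12)$. As functions of $s$, by \eqref{henon},
\begin{equation}\label{sys}
\xi'=N+\ep(\xi^2-\xi),\qquad N'=N(2-\nu\xi),\qquad V'=\xi-2 .
\end{equation}
As $s\to-\infty$ we have $\xi\to0$ and $N/\xi\to\ep(\alpha+3)=2+\ep$, while $\xi\to+\infty$ at the edge of the support. Also $\xi(0)=2$, and $\xi'>0$ wherever $\xi\ge1$. Hence $0<\xi\le2$ for $s\le0$.

Suppose that $N\ge\xi/2$ on $(-\infty,s_1]$ for some $s_1\le0$. There $\xi'\ge\xi/4$, so $\int_{-\infty}^s\xi\le4\xi(s)$. The function $J=N-2\xi+\nu\xi^2/2$ vanishes at $-\infty$ and satisfies $J'=\ep(\nu\xi-2)(\xi^2-\xi)$. Thus $|J|\le C\ep\xi$, and $N\ge(2-\nu-C\ep)\xi\ge3\xi/4$ on $(-\infty,s_1]$. By continuity we may take $s_1=0$. We obtain
\[
N(0)=2+O(\ep),\qquad \log\frac{y(0)}{y(1)}=\ep\int_{-\infty}^0\xi\,ds\le8\ep,
\]
and $\xi$ is increasing on its whole domain.

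By continuous dependence in \eqref{sys}, $(\xi,N)\to(2+2\tanh s,\,2\sech^2s)$ in $C^1_{\rm loc}(\R)$. This gives the limit of $V$. Since $V$ is convex and nonnegative, and $|V'(\pm1)|\to2\tanh1>1$, we get $V\ge|s|-1$.

Finally, $p=1/\ep+k+\frac12$ and $\rho(1)=N(0)/(2\ep)$, so that
\[
d(r^2U')=r^2\rho\,dr=\tfrac12N(0)\,e^{-V}(2y)^{k+1/2}e^{\ep s}\,ds .
\]
The density on the right is at most $Ce^{-|s|+\ep s}$ and tends to $\sech^2s$. All the remaining claims follow by integration and dominated convergence.
\end{proof}

Since $\ep^{-1}\log(2y)=-V-2s$, Theorem \ref{profile} is proved.

\medskip

We pass to phase space. Let $w=x\cdot v/r$ be the radial velocity and $\omega=L/r^2$ the angular velocity. We regard $f$ as a function of $(r,w,L)$ and write $F_E\le0$, $F_L\ge0$ for the partial derivatives of $F$. Then
\begin{equation}\label{chain}
\de_wf=wF_E,\qquad\de_Lf=\omega F_E+F_L .
\end{equation}
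With $d\mu=2\pi L\,dr\,dw\,dL$ we have $\int f\psi(r)\,d\mu=\int_0^\infty r^2\rho\psi\,dr$. We rescale by
\[
r=e^{\ep s},\qquad w=\sqrt\ep\,u,\qquad L=e^{-\ep h/2},
\]
and we set
\[
j=\frac2\ep(E_0-E)=\frac{e^{-\ep V}-e^{-\ep h}}{\ep r^2}-u^2,\qquad\cE=u^2+2\log\cosh s .
\]
Then $j\to h-\cE$ locally uniformly. On the support of $f$ we have $j\ge0$, hence $0\le V\le h$ and
\begin{equation}\label{supp}
|s|\le h+1,\qquad u^2+j\le h\,e^{2\ep(h+1)} .
\end{equation}

We write $X=\cO(\delta)$ if, for every $\eta>0$, one has $|X|\le C_\eta\delta e^{\eta h}$ on the support of $f$ for all small $\ep$. By \eqref{supp}, $u=\cO(1)$, and any fixed monomial in $r^{\pm1},L^{\pm1}$ is $1+\cO(\ep)$.

\begin{lemma}\label{phase}
We have
\begin{equation}\label{moments}
\int\bigl(f+\ep|F_E|+\ep F_L\bigr)e^{h/2}\,d\mu\le C .
\end{equation}
If $X_\ep=\cO(1)$ converges a.e.\ on $\{h>\cE\}$ to a function $X(s,u)$, then
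\begin{equation}\label{weak}
\lim_{\ep\to0}\ep\int F_LX_\ep\,d\mu=-\lim_{\ep\to0}\ep\int F_EX_\ep\,d\mu=\frac2{\sqrt\pi}\iint Xe^{-\cE}\,ds\,du .
\end{equation}
\end{lemma}

\begin{proof}
For some constant $C_\ep$,
\[
f\,d\mu=C_\ep\,j_+^ke^{-h+\ep s}\,ds\,du\,dh,\qquad\ep F_L=\frac{\ep\alpha}Lf,\qquad\ep F_E=-\frac{2k}jf .
\]
By \eqref{supp} and dominated convergence, $j_+^ke^{-h+\ep s}\to(h-\cE)_+^ke^{-h}$ in $L^1(e^{3h/4}ds\,du\,dh)$, also after division by $L$. The limit has integral $2\sqrt\pi\,\Gamma(k+1)$. So \eqref{limits} gives $C_\ep\to C_0=1/(\sqrt\pi\,\Gamma(k+1))$, and the density of $\ep F_L\,d\mu$ tends to $2C_0(h-\cE)_+^ke^{-h}$ in the same space.

The density of $\ep|F_E|\,d\mu$ tends a.e.\ to $2kC_0(h-\cE)_+^{k-1}e^{-h}$. Since $\de_hj=L^2/r^2\to1$ locally uniformly, it is bounded in $L^q_{\rm loc}$ for some $q>1$, and so it converges in $L^1_{\rm loc}$. The function $Le^{3h/4}$ is decreasing in $L$, so an integration by parts gives $\int\de_Lf\,e^{3h/4}d\mu\ge0$. By \eqref{chain},
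\[
\ep\int\omega|F_E|e^{3h/4}d\mu\le\ep\int F_Le^{3h/4}d\mu\le C .
\]
As $1/\omega=\cO(1)$, the convergence holds in $L^1(e^{h/2}ds\,du\,dh)$. This proves \eqref{moments}. The integral in $h$ of either limit density is $2\pi^{-1/2}e^{-\cE}$, and \eqref{weak} follows.
\end{proof}

\section{Asymptotic estimates for non--spherical perturbations}

We fix $\ell\ge1$, put $\Lambda=\ell(\ell+1)$, and let $\lambda$ vary in a compact subset of $\{\re\lambda>0\}$. All estimates are uniform on this set. Let
\[
(\varphi,\psi)=\int_0^\infty\bigl(r^2\varphi'\psi'+\Lambda\varphi\psi\bigr)dr,\qquad\|\varphi\|^2=(\varphi,\bar\varphi),
\]
and let $H$ be the complex Hilbert space defined by this norm. Our forms are bilinear, not sesquilinear. The Cauchy--Schwarz inequality gives
\begin{equation}\label{point}
|\psi(r)|^2\le r^{-1}\|\psi\|^2,\qquad|\psi(r)-\psi(1)|^2\le|1-r^{-1}|\,\|\psi\|^2 .
\end{equation}
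In particular $\psi=\psi(1)+\cO(\sqrt\ep)\|\psi\|$.

The radial motion is generated by
\[
T=w\,\de_r+\Bigl(\frac{L^2}{r^3}-U'\Bigr)\de_w .
\]
It preserves $E$, $L$ and $\mu$. Its orbits in $\{f>0\}$ are periodic or stationary, because $r^3U'$ is increasing. For each $m$ we define
\[
z=\lambda+im\omega,\qquad z_0=\lambda+im,\qquad G=imF_L-\lambda F_E,\qquad\cR=(T+z)^{-1},
\]
leaving the index $m$ understood. If $X_t$ denotes the value of $X$ at time $t$ along an orbit, then
\begin{equation}\label{res}
\cR X=\int_0^\infty\exp\Bigl(-\int_{-t}^0z_{t'}\,dt'\Bigr)X_{-t}\,dt .
\end{equation}
Hence $\cR$ has norm at most $1/\re\lambda$ with respect to
\[
\|X\|_*^2=\int(|F_E|+F_L)|X|^2\,d\mu,
\]
and it is holomorphic in $\lambda$. By \eqref{moments},
\begin{equation}\label{star}
X=\cO(\delta)\quad\Longrightarrow\quad\|X\|_*\le C\delta/\sqrt\ep\quad\text{and}\quad\int f|X|\,d\mu\le C\delta .
\end{equation}

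\begin{lemma}\label{reduce}
The number $\lambda$ belongs to $\Sigma_\ell(\alpha)$ if and only if $A(\varphi,\cdot)=0$ for some $\varphi\in H\setminus\{0\}$, where $A$ is the bounded form on $H$ given by
\[
A(\varphi,\psi)=(\varphi,\psi)+\sum_mc_m\int\bigl(F_E\varphi+G\cR\varphi\bigr)\psi\,d\mu .
\]
\end{lemma}

\begin{proof}
Boundedness, for fixed $\ep$, follows from \eqref{point} and \eqref{star}. Let $\phi=\varphi Y$. Then $\phi\in\dot H^1$ exactly when $\varphi\in H$. Since $\int|\nabla_vf|\,dv$ is bounded and has compact support, $\nabla\phi\cdot\nabla_vf\in L^1$. So the first equation in \eqref{lin} has a unique solution $g\in L^1$, obtained by integrating along trajectories.

For $L>0$ write $x=rn_1$ and $v=wn_1+(L/r)n_2$, with $n_1,n_2$ orthonormal, and expand
\[
Y(n_1\cos\theta+n_2\sin\theta)=\sum_mY_m(n_1,n_2)e^{im\theta}.
\]
Along a trajectory the frame $(n_1,n_2)$ turns in its own plane with angular velocity $\omega$, so $\frac d{dt}Y_m=im\omega Y_m$. Moreover, by \eqref{chain},
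\[
\nabla\phi\cdot\nabla_vf=\sum_mY_m\bigl(\varphi'\de_wf+im\varphi\,\de_Lf\bigr)=\sum_mY_m\bigl(F_E(T+z)\varphi+G\varphi\bigr).
\]
Therefore $g=\sum_mY_m(F_E\varphi+G\cR\varphi)$. The mean of $Y(n_1\cos\theta+n_2\sin\theta)$ over $n_2\perp n_1$ is $P_\ell(\cos\theta)Y(n_1)$, so the mean of $Y_m$ is $c_mY(n_1)$. It follows that
\[
r^2\rho_g=2\pi Y\sum_mc_m\iint(F_E\varphi+G\cR\varphi)\,L\,dL\,dw ,
\]
and $A(\varphi,\cdot)=0$ is the weak form of $\Delta\phi=\rho_g$.
\end{proof}

The weights $F_E$ and $G$ are of size $1/\ep$. To exhibit the cancellations we introduce
\[
S=\cR-\frac1z,\qquad[X]=\min_{c\in\mathbb C}\|X-cz\|_* .
\]
Since $z=z_0+\cO(\ep)$, we deduce from \eqref{point} and \eqref{star} that
\begin{equation}\label{semi}
[\psi]\le C\|\psi\|\ \text{ for }\psi\in H,\qquad[X]\le C\sqrt\ep\ \text{ if }X=1+\cO(\ep).
\end{equation}

\begin{lemma}\label{Slemma}
If $X_1,X_2$ are even in $w$ and have finite norm $\|\cdot\|_*$, then
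\[
\int GX_1\,SX_2\,d\mu=\int GX_2\,SX_1\,d\mu,\qquad\Bigl|\int GX_1\,SX_2\,d\mu\Bigr|\le C[X_1][X_2].
\]
In particular $A$ is symmetric.
\end{lemma}

\begin{proof}
The measure $G\,d\mu$ is invariant under the flow and under $w\mapsto-w$. This reflection reverses the flow and fixes $z$, so \eqref{res} gives the symmetry. Next, $(T+z)1=z$, hence $\cR z=1$ and $Sz=0$. By the symmetry we may therefore subtract multiples of $z$ from both $X_1$ and $X_2$. Finally, $S$ has norm at most $2/\re\lambda$, and $|G|\le C(|F_E|+F_L)$.
\end{proof}

Set $x_m=im/z_0$. Since $c_m=c_{-m}$, $P_\ell(1)=1$ and $P_\ell'(1)=\Lambda/2$, we have
\begin{equation}\label{sums}
\sum c_m=1,\quad\sum c_mx_m=a,\quad\sum c_m(x_m^2-x_m)=\lambda a',\quad\sum c_mz_0^2=\lambda^2-\frac\Lambda2 .
\end{equation}
By \eqref{chain},
\begin{equation}\label{local}
F_E+\frac Gz=\frac{im}z\,\de_Lf,
\end{equation}
so that
\begin{equation}\label{A1}
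A(\varphi,\psi)=(\varphi,\psi)+\sum_mc_m\int\Bigl(\frac{im}z\de_Lf\,\varphi\psi+G\psi\,S\varphi\Bigr)d\mu .
\end{equation}
We integrate by parts in $L$. Since $-L^{-1}\de_L(imL/z)=x_m^2-x_m+\cO(\ep)$, we obtain
\begin{equation}\label{A2}
A(\varphi,\psi)=(\varphi,\psi)+\int f\varphi\psi\,\bigl(\lambda a'+\cO(\ep)\bigr)d\mu+\sum_mc_m\int G\psi\,S\varphi\,d\mu .
\end{equation}

Two test functions carry the instability. They are
\[
\varphi_0=\min\{r^\ell,r^{-\ell-1}\},\qquad\varphi_1=U'-\psi_0,\qquad\text{where}\quad
\psi_0=\begin{cases}r^\ell,&r\le1,\\2r^{-2}-r^{-\ell-1},&r\ge1.\end{cases}
\]
The first corresponds to moving mass along the shell, the second to bending the shell. The norm of $\varphi_1$ is of order $\ep^{-1/2}$, and yet $A(\varphi_1,\varphi_1)$ has a finite limit.

\begin{proposition}\label{block}
As $\ep\to0$, uniformly in $\psi\in H$,
\begin{align}
A(\varphi_0,\psi)&=(2\ell+1+2\lambda a')\,\psi(1)+o(1)\|\psi\|,\label{b0}\\
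A(\varphi_1,\psi)&=(1-4a)\,\psi(1)+o(1)\|\psi\|,\label{b1}\\
A(\varphi_1,\varphi_1)&=2\lambda^2-\ell^2+\ell+3+o(1).\label{b2}
\end{align}
\end{proposition}

\begin{proof}
The functions $\varphi_0$ and $\psi_0$ are Lipschitz and equal to $1$ at $r=1$, so both are $1+\cO(\ep)$. If $\varphi$ is one of them, \eqref{A2}, \eqref{limits}, \eqref{semi} and Lemma \ref{Slemma} give
\begin{equation}\label{lip}
A(\varphi,\psi)=(\varphi,\psi)+2\lambda a'\psi(1)+o(1)\|\psi\| .
\end{equation}
Integrating by parts on $(0,1)$ and on $(1,\infty)$, we find
\begin{equation}\label{dir}
(\varphi_0,\psi)=(2\ell+1)\psi(1),\qquad(\psi_0,\psi)=2(\Lambda-2)\int_1^\infty\frac\psi{r^2}\,dr+3\psi(1).
\end{equation}
This proves \eqref{b0}.

We turn to $U'$, for which we use the equation of motion $U'=L^2/r^3-Tw$. Put
\[
q=\lambda(r-1)+imL\Bigl(1-\frac1r\Bigr),\qquad b=\frac{L^2}{r^3}-zq=1+\cO(\ep).
\]
Then $Tq=zw$, and hence $U'=(T+z)(q-w)+b$. So $\cR U'=q-w+\cR b$, that is,
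\begin{equation}\label{key}
SU'=-w+\frac{Tw}z+Sb .
\end{equation}
We insert this in \eqref{A1}. The term $-w$ is odd in $w$ and contributes nothing. By \eqref{local},
\[
A(U',\psi)=(U',\psi)-\int F_E\psi\,Tw\,d\mu+\sum_mc_m\int\Bigl(\frac{imL^2}{r^3z}\,\de_Lf\,\psi+G\psi\,Sb\Bigr)d\mu .
\]
Integrating by parts along the orbits, and then in $w$,
\[
-\int F_E\psi\,Tw\,d\mu=\int w\,\de_wf\,\psi'\,d\mu=-\int_0^\infty r^2\rho\psi'\,dr .
\]
On the other hand, the Poisson equation $U''=\rho-2U'/r$ gives
\[
(U',\psi)=\int_0^\infty\bigl(r^2\rho\psi'+2r\rho\psi+(\Lambda-2)U'\psi\bigr)dr .
\]
The terms containing $\psi'$ cancel. Since $-L^{-1}\de_L\bigl(imL^3/(r^3z)\bigr)=x_m^2-3x_m+\cO(\ep)$, we arrive at
\begin{equation}\label{AU}
A(U',\psi)=(\Lambda-2)\int_0^\infty U'\psi\,dr+\int f\psi\,\bigl(2-2a+\lambda a'+\cO(\ep)\bigr)d\mu+\sum_mc_m\int G\psi\,Sb\,d\mu .
\end{equation}
The last sum is $O(\sqrt\ep)\|\psi\|$ by Lemma \ref{Slemma}. So, by \eqref{limits},
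\[
A(U',\psi)=2(\Lambda-2)\int_1^\infty\frac\psi{r^2}\,dr+(4-4a+2\lambda a')\psi(1)+o(1)\|\psi\| .
\]
Subtracting $A(\psi_0,\psi)$, given by \eqref{lip} and \eqref{dir}, we get \eqref{b1}.

Now take $\psi=\varphi_1$ in \eqref{AU}. By \eqref{limits} the first term tends to
\[
2(\Lambda-2)\int_1^\infty r^{-\ell-3}\,dr=2(\ell-1).
\]
The second tends to $0$, because $\varphi_1$ is uniformly bounded and $\int f\varphi_1\,d\mu\to2-2=0$. In the third, $\psi_0$ contributes $O(\ep)$. For $U'$ we use Lemma \ref{Slemma} and apply \eqref{key} a second time:
\[
\int GU'\,Sb\,d\mu=\int Gb\,SU'\,d\mu=\int G\,\frac bz\,Tw\,d\mu+O(\ep)=-\int Gw^2\,\de_r\Bigl(\frac bz\Bigr)d\mu+O(\ep).
\]
Here $b/z=L^2/(r^3z)-q$ and $\de_rq=z$, so
\[
-\de_r\Bigl(\frac bz\Bigr)=\frac{3-2x_m+z_0^2}{z_0}+\cO(\ep).
\]
We have $w^2=\ep u^2$ and $\pi^{-1/2}\iint u^2e^{-\cE}ds\,du=1$. Hence \eqref{weak} gives
\[
\int GU'\,Sb\,d\mu=2(3-2x_m+z_0^2)+o(1).
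\]
Summing over $m$ with \eqref{sums}, we obtain
\[
A(U',\varphi_1)=2(\ell-1)+6-4a+2\lambda^2-\Lambda+o(1).
\]
By \eqref{b1} and symmetry, $A(\psi_0,\varphi_1)=1-4a+o(1)$. The difference of the two is \eqref{b2}.
\end{proof}

It remains to show that no other direction matters. Let
\[
W=\Bigl\{\chi\in H:\ \chi(1)=0,\ \int_\R\chi(e^{\ep s})\tanh s\,\sech^2s\,ds=0\Bigr\}.
\]
Both functionals are continuous on $H$, by \eqref{point}. Their values are $(1,o(1))$ on $\varphi_0$. They are $(0,\frac23+o(1))$ on $\varphi_1$, since $\varphi_1(e^{\ep s})\to\tanh s$ boundedly. Thus, for small $\ep$,
\begin{equation}\label{split}
H=\mathbb C\varphi_0\oplus\mathbb C\varphi_1\oplus W .
\end{equation}

\begin{proposition}\label{coer}
For small $\ep$ we have $\re A(\chi,\bar\chi)\ge\frac12\|\chi\|^2$ for all $\chi\in W$.
\end{proposition}

\begin{proof}
Take sequences $\ep_n\to0$, $\lambda_n\to\lambda$ and $\chi_n\in W$ with $\|\chi_n\|=1$. It is enough to show that, along a subsequence, $A(\chi_n,\bar\chi_n)$ has a real limit which is at least $2/3$.

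Put $\zeta_n(s)=\ep_n^{-1/2}\chi_n(e^{\ep_ns})$. Then $\zeta_n(0)=0$, $\int|\zeta_n'|^2e^{\ep_ns}ds\le1$ and $|\zeta_n(s)|^2\le|s|e^{\ep_n|s|}$. A subsequence converges locally uniformly to a function $\zeta$ with
\[
\int_\R|\zeta'|^2ds\le1,\qquad\int_\R\zeta\tanh s\,\sech^2s\,ds=0 .
\]
In the variable $\tanh s$, the eigenvalue problem $-\zeta''=\kappa\,\zeta\sech^2s$ is Legendre's. Its eigenvalues are $0,2,6,\dots$, and the first two eigenfunctions are $1$ and $\tanh s$. Consequently
\begin{equation}\label{leg}
\min_{c\in\mathbb C}\int_\R|\zeta-c|^2\sech^2s\,ds\le\frac16 .
\end{equation}

In the fast time $\tau=t/\sqrt\ep$ the radial motion reads
\[
\frac{ds}{d\tau}=\frac ur,\qquad\frac{du}{d\tau}=\frac{L^2}{r^3}-U' .
\]
By Proposition \ref{prof} this vector field tends locally uniformly to $(u,-\tanh s)$, whose orbits are the level curves of $\cE$. Fix $(s,u,h)$ with $0<\cE<h$. The limit orbit through this point is periodic and crosses $u=0$ transversally. So the orbits for $\ep_n$ converge to it, together with their periods in $\tau$. Their periods in $t$ therefore tend to $0$, and $z\to\lambda+im$ uniformly on them. From \eqref{res} we deduce that
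\[
S\zeta_n\to\frac{\Pi\zeta-\zeta}{\lambda+im}\quad\text{on }\{0<\cE<h\},
\]
where $\Pi$ is the time average over the limit orbits. Note that $\Pi$ is the orthogonal projection of $L^2(e^{-\cE}ds\,du)$ onto the functions of $\cE$.

Since $h$ is constant on orbits, \eqref{supp} and \eqref{res} give $\bar\zeta_nS\zeta_n=\cO(1)$. Hence \eqref{weak} applies, and for each $m$
\[
\int G\bar\chi_n\,S\chi_n\,d\mu=\ep_n\int G\bar\zeta_n\,S\zeta_n\,d\mu\to-\frac2{\sqrt\pi}\iint|\zeta-\Pi\zeta|^2e^{-\cE}ds\,du .
\]
Constants are functions of $\cE$, and $\int e^{-\cE}du=\sqrt\pi\sech^2s$. So by \eqref{leg} this limit is at least $-1/3$. The middle term of \eqref{A2} is $O(\ep_n)$, because $\chi_n(1)=0$. Thus $\lim A(\chi_n,\bar\chi_n)\ge1-1/3$.
\end{proof}

\section{Existence of growing modes}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $\lambda$ range in a bounded open set whose closure lies in $\{\re\lambda>0\}$, and let $\ep$ be small. By Proposition \ref{coer} and the Lax--Milgram lemma there are unique $\chi_0,\chi_1\in W$, holomorphic in $\lambda$, such that
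\[
A(\varphi_i+\chi_i,\chi)=0\qquad\text{for all }\chi\in W,\quad i=0,1 .
\]
Functions in $W$ vanish at $r=1$. So \eqref{b0} and \eqref{b1} give $\|\chi_i\|\to0$, and then $A(\chi_i,\varphi_j)\to0$. By \eqref{split} and Lemma \ref{reduce}, $\lambda\in\Sigma_\ell(\alpha)$ exactly when the $2\times2$ matrix with entries $A(\varphi_i+\chi_i,\varphi_j)$ is singular. This matrix is holomorphic in $\lambda$, and by Proposition \ref{block} it converges uniformly to
\[
\begin{pmatrix}2\ell+1+2\lambda a'&1-4a\\1-4a&2\lambda^2-\ell^2+\ell+3\end{pmatrix}.
\]
The determinant of the limit is $\cD_\ell$, and Hurwitz's theorem proves (i).

\medskip

(ii) The function $\cD_\ell$ is rational in $\kappa=\lambda^2$. For $\ell=1$ we have $a=1/(\kappa+1)$, and for $\ell=2$ we have $a=3/(\kappa+4)$. This gives
\[
(\kappa+1)^2\cD_1=6\kappa(\kappa^2+2\kappa+3),\qquad(\kappa+4)^2\cD_2=2(5\kappa^3+30\kappa^2+102\kappa+8).
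\]
The last cubic has positive derivative on $\R$ and is positive at $0$. So in both cases there are one root $\kappa\le0$ and two non--real roots, as claimed.

Let $\ell\ge3$, so that $\ell^2-\ell-3\ge3$, and put $Q=2\ell+1+2\lambda a'$. On the imaginary axis, away from the poles, the numbers $x_m$ are real. By \eqref{sums}, $Q\ge2\ell+\frac12$ there, and therefore $\cD_\ell<0$.

The poles are the $2\lceil\ell/2\rceil$ points $-im$ with $m\ne0$. Each is exactly double, since the coefficient of $x_m^2$ there is
\[
-2c_m(2m^2+\ell^2-\ell-3)-16c_m^2\ne0 .
\]
Also $\cD_\ell\sim2(2\ell+1)\lambda^2$ at infinity. Hence $\cD_\ell$ has $4\lceil\ell/2\rceil+2$ zeros. It is even and has no imaginary zero, so $2\lceil\ell/2\rceil+1$ of its zeros have positive real part.

We finally show that exactly one of these is real. For $\kappa>0$ let $t_m=m^2/(\kappa+m^2)\in[0,1)$. Then
\[
a=\sum c_mt_m,\qquad Q=2\ell+1-4\sum c_mt_m(1-t_m),\qquad\kappa\frac{dt_m}{d\kappa}=-t_m(1-t_m).
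\]
So $|1-4a|\le3$, $Q\ge6$, $|da/d\kappa|\le1/(4\kappa)$ and $|dQ/d\kappa|\le1/\kappa$. The function
\[
\frac{\cD_\ell}Q=2\kappa-(\ell^2-\ell-3)-\frac{(1-4a)^2}Q
\]
is negative for $\kappa<3/2$. For $\kappa\ge3/2$ its derivative is at least $2-5/(4\kappa)>1$. It thus has exactly one positive zero, which is simple.
\end{proof}

\begin{remark}
The largest growth rate of $f_\alpha$, measured in units of the orbital frequency, tends to infinity with $\alpha$. Indeed, let $\lambda=i\ell+\ell^{1/3}\zeta$, with $\zeta$ in a compact subset of $\{\re\zeta>0\}$, and write $m=2n-\ell$. For $n>\ell/2$ we have $x_m=O(1)$. For $n\le\ell/2$ we have $c_m\le C((n+1)\ell)^{-1/2}$ and $|x_m|\le C\ell/(\ell^{1/3}+n)$, and $c_m\sim\pi^{-1}(n\ell)^{-1/2}$ when $1\ll n\ll\ell$. Hence $a=O(\ell^{1/3})$ and, by convergence of Riemann sums,
\[
-\frac{\cD_\ell(\lambda)}{6\ell^3}\to1-\frac1\pi\int_0^\infty\frac{dx}{\sqrt x\,(\zeta+2ix)^2}=1-e^{-i\pi/4}(2\zeta)^{-3/2}\qquad(\ell\to\infty).
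\]
So $\cD_\ell$ has a zero $i\ell+\frac14(\sqrt3-i+o(1))\ell^{1/3}$, and Theorem \ref{main} applies to each fixed $\ell$.
\end{remark}

\section{Symmetry breaking for the nonlinear flow}

We now fix $k>1$ and $\alpha\ge2$ so large that a growing mode exists. Constants may depend on $\alpha$. With $\beta=\min\{\frac12,k-1\}$ we have $f_\alpha\in C^{1,\beta}_c(\R^6)$ and $U\in C^2(\R^3)$. We follow the bootstrap scheme of Guo and Strauss \cite{GS}. As in Lin's work on BGK waves \cite{Lin}, it helps that the steady trajectories have no positive Lyapunov exponent.

Let $\Phi_t$ be the flow of $\dot x=v$, $\dot v=-\nabla U(x)$. Fix $E_0<E_1<E_2<0$. The set $\Gamma=\{E\le E_2\}$ is compact and invariant.

\begin{lemma}\label{lyap}
For every $\eta>0$ we have $\|d\Phi_t\|\le C_\eta e^{\eta|t|}$ on $\Gamma$.
\end{lemma}

\begin{proof}
By reversibility we consider $t\ge0$. By Schreiber's theorem \cite{Sch}, $\lim_{t\to\infty}t^{-1}\log\max_\Gamma\|d\Phi_t\|$ is the supremum of the top Lyapunov exponents of the ergodic invariant measures on $\Gamma$. Suppose that one of them is positive. Since $\det d\Phi_t=1$, that measure also has a negative exponent. By the theorems of Oseledets and Poincar\'e there are a recurrent point $P=(x,v)$ and a vector $\zeta\ne0$ with $d\Phi_t(P)\zeta\to0$. Since $\nabla^2U(0)=0$, we have $P\ne0$.

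The differentials of the first integrals $E$ and $x\times v$ take constant values on $d\Phi_t(P)\zeta$, so they vanish on $\zeta$. Let $\mathcal V$ be the span at $P$ of the corresponding Hamiltonian fields $(v,-\nabla U)$ and $(n\times x,n\times v)$, $n\in\R^3$. Then $\zeta$ lies in the symplectic orthogonal $\mathcal V^\perp$. We claim that $\zeta\in\mathcal V$.

If $L=0$, then $\mathcal V$ is three--dimensional and isotropic, so $\mathcal V^\perp=\mathcal V$. If $L>0$ and the orbit is not circular, then $\dim\mathcal V=4$. In this case $\mathcal V^\perp$ is spanned by $(v,-\nabla U)$ and by the rotation about $x\times v$, so it lies in $\mathcal V$. If the orbit is circular, then $dL(\zeta)=0$, and the variation $r_1$ of the radius solves $\ddot r_1+(\rho+U'/r)r_1=0$, with a constant positive coefficient. Since $r_1\to0$, it vanishes identically. So $dr$, $dw$ and $dL$ vanish on $\zeta$, which is therefore an infinitesimal rotation. The claim is proved.

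Thus $\zeta=\mathcal X(P)$ for a continuous vector field $\mathcal X$ which is invariant under the flow. Then $\mathcal X(\Phi_tP)=d\Phi_t(P)\zeta\to0$, which contradicts the recurrence of $P$.
\end{proof}

Let $\mathcal B$ be the space of complex functions in $C^{\beta/2}(\R^3)$ supported in the ball $\{U\le E_2\}$. From now on $\|\cdot\|$ is its norm. For $\sigma\in\mathcal B$ set
\[
\mathcal Q\sigma=\nabla U_\sigma\cdot\nabla_vf_\alpha,\qquad K(t)\sigma=\int(\mathcal Q\sigma)\circ\Phi_{-t}\,dv .
\]
Schauder's estimate and Lemma \ref{lyap} give
\[
\|\nabla U_\sigma\|_{C^1}+\|\mathcal Q\sigma\|_{C^\beta}\le C\|\sigma\|,\qquad\|K(t)\sigma\|_{C^\beta}\le C_\eta e^{\eta t}\|\sigma\| .
\]
So $K(t)$ is compact on $\mathcal B$. By interpolation between $C^0$ and $C^\beta$ it is norm--continuous in $t$. Hence $\hat K(\lambda)=\int_0^\infty e^{-\lambda t}K(t)\,dt$ is compact for $\re\lambda>0$. We write $M_{x_0}$ for the spherical mean about the point $x_0\in\R^3$.

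\begin{lemma}\label{volt}
There are $\lambda$ with $\gamma=\re\lambda>0$ and $\sigma_*\in\mathcal B$ with $\hat K(\lambda)\sigma_*=\sigma_*$, $\re\sigma_*\ne0$ and $\int x\sigma_*\,dx=0$, such that either $\sigma_*$ is radial or $M_0\sigma_*=0$. Moreover, with $\gamma'=(1+\beta/2)\gamma$, every continuous $\varsigma:[0,t_0]\to\mathcal B$ satisfies
\begin{equation}\label{PW}
\sup_{0\le t\le t_0}e^{-\gamma't}\|\varsigma(t)\|\le C\sup_{0\le t\le t_0}e^{-\gamma't}\Bigl\|\varsigma(t)-\int_0^tK(t-t')\varsigma(t')\,dt'\Bigr\|,
\end{equation}
with $C$ independent of $t_0$.
\end{lemma}

\begin{proof}
A growing mode satisfies $g=\int_0^\infty e^{-\lambda t}(\nabla\phi\cdot\nabla_vf_\alpha)\circ\Phi_{-t}\,dt$, so it has compact support. Starting from $\nabla\phi\in L^2$, we get in turn $\rho_g\in L^2$, $\nabla\phi\in L^6$, $\rho_g\in L^6$, $\nabla\phi\in C^{1/2}_{\rm loc}$ and, by Lemma \ref{lyap}, $\rho_g\in C^\beta$. Thus the set of $\lambda$ with $\re\lambda>0$ and $\ker(I-\hat K(\lambda))\ne0$ is not empty. Its real parts are bounded, because $\hat K(\lambda)\to0$ as $\re\lambda\to+\infty$. We choose $\lambda$ in it so that $\gamma'$ exceeds their supremum.

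By the Fredholm alternative, $I-\hat K$ is invertible on the closed half--plane to the right of $\gamma'$. We use the operator--valued Paley--Wiener theorem \cite[Theorem 0.7]{Pr}: if a kernel in $L^1(0,\infty;\mathcal L(\mathcal B))$ is such that $I$ minus its Laplace transform is invertible on the closed right half--plane, then its resolvent kernel is also in $L^1(0,\infty;\mathcal L(\mathcal B))$. Applied to $e^{-\gamma't}K(t)$, this gives \eqref{PW}.

Since $\hat K(\lambda)$ commutes with $M_0$, we can choose the eigenfunction $\sigma_*$ either radial or with zero spherical mean. Multiplying by $i$ if needed, we have $\re\sigma_*\ne0$. The corresponding $g$ solves \eqref{lin} with $\rho_g=\sigma_*$. Testing with $x$ and with $v$ gives
\[
\lambda^2\int x\sigma_*\,dx=\lambda\iint vg\,dx\,dv=-\int\bigl(\sigma_*\nabla U+\rho\nabla U_{\sigma_*}\bigr)dx .
\]
The last integral vanishes, because the gradient of the Newtonian kernel is odd.
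\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlin}]
Let $\sigma_1(t)=\re(e^{\lambda t}\sigma_*)$, so that
\begin{equation}\label{s1}
\sigma_1(t)=\int_{-\infty}^tK(t-t')\sigma_1(t')\,dt' .
\end{equation}
For small $\delta>0$ put $t_\delta=2\gamma^{-1}\log(1/\delta)$. We start from $f(-t_\delta)=f_\alpha$, and for $-t_\delta\le t\le0$ we transport $f$ by the flow of the prescribed potential $U+\delta U_{\sigma_1(t)}$. Then $f(0)$ is nonnegative, of class $C^1_c$, and equimeasurable with $f_\alpha$. For $t\ge0$ we let $f$ be the solution of \eqref{VP} with this datum, which is global and classical by \cite{Pf}.

Define $\sigma(t)=\delta\sigma_1(t)$ for $t<0$ and $\sigma(t)=\rho_f(t)-\rho$ for $t\ge0$. Let $\Psi_{t',t}$ be the flow of the potential $U+U_\sigma$ from time $t$ to time $t'$. Differentiating $f_\alpha$ along this flow, we find
\begin{equation}\label{duh}
f(t)-f_\alpha=\int_{-t_\delta}^t(\mathcal Q\sigma(t'))\circ\Psi_{t',t}\,dt' .
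\end{equation}
We claim that there is $\kappa_0>0$, independent of $\delta$, such that
\begin{equation}\label{boot}
\|\sigma(t)-\delta\sigma_1(t)\|\le C\kappa^{1+\beta/2}\qquad\text{whenever $t\ge0$ and }\kappa:=\delta e^{\gamma t}\le\kappa_0 .
\end{equation}

Fix such a $t$, and assume that
\begin{equation}\label{hyp}
\sigma(t')\in\mathcal B,\qquad\|\sigma(t')\|\le(\|\sigma_*\|+1)\,\delta e^{\gamma t'}\qquad\text{for }-t_\delta\le t'<t .
\end{equation}
This is true for $t=0$. On $[-t_\delta,t]$ the energy $E$ then varies by at most $C\kappa$ along a perturbed trajectory in $\Gamma$. So for $\kappa_0$ small, trajectories which meet $\{E\le E_1\}$ stay in $\Gamma$. Also $f(t)$ and the integrands in \eqref{duh} are supported in $\{E\le E_0+C\kappa\}$, at a fixed positive distance from $\{E\ge E_1\}$.

Let $\eta=\gamma/2$. By Lemma \ref{lyap} there is $t_*$ with $\|d\Phi_{-t_*}\|\le\frac12e^{\eta t_*}$ on $\Gamma$. Since $\nabla^2U$ is uniformly continuous and $\|\nabla U_\sigma\|_{C^1}\le C\kappa_0$, for $\kappa_0$ small the perturbed backward flow over any interval of length $t_*$ has derivative at most $e^{\eta t_*}$ along these trajectories. The chain rule then yields the first of the bounds
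\[
\|d\Psi_{t',t}\|\le Ce^{\eta(t-t')},\qquad|\Psi_{t',t}-\Phi_{t'-t}|\le C\kappa\,e^{\eta(t-t')}\qquad\text{on }\{E\le E_1\}.
\]
The second follows by integrating, over $t'\le\tau\le t$, the inequality
\[
\Bigl|\frac d{d\tau}\,\Phi_{t'-\tau}\circ\Psi_{\tau,t}\Bigr|\le Ce^{\eta(\tau-t')}\,\delta e^{\gamma\tau}.
\]
Therefore the difference $\mathcal N=(\mathcal Q\sigma(t'))\circ\Psi_{t',t}-(\mathcal Q\sigma(t'))\circ\Phi_{t'-t}$ satisfies
\[
\|\mathcal N\|_{C^\beta}\le C\delta e^{\gamma t'+\eta(t-t')},\qquad\|\mathcal N\|_\infty\le C\kappa^\beta\delta e^{\gamma t'+\eta(t-t')} .
\]
By interpolation, $\|\mathcal N\|_{C^{\beta/2}}\le C\kappa^{\beta/2}\delta e^{\gamma t'+\eta(t-t')}$. Integrating \eqref{duh} in $v$, we get
\[
\Bigl\|\sigma(t)-\int_{-t_\delta}^tK(t-t')\sigma(t')\,dt'\Bigr\|\le C\kappa^{1+\beta/2}.
\]
We subtract $\delta$ times \eqref{s1}. In that identity the times $t'<-t_\delta$ then contribute at most $C\delta e^{\eta t}e^{-\gamma t_\delta/2}\le C\kappa^2$. Thus $\varsigma=\sigma-\delta\sigma_1$ satisfies
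\[
\Bigl\|\varsigma(t)-\int_0^tK(t-t')\varsigma(t')\,dt'\Bigr\|\le C\delta^{1+\beta/2}e^{\gamma't},
\]
and the same holds at all earlier nonnegative times. So \eqref{PW} gives \eqref{boot} under the assumption \eqref{hyp}. For $\kappa_0$ small this improves the bound in \eqref{hyp}, and the support of $f(t)$ stays in the interior of $\Gamma$. Since $f$ is of class $C^1$ for $t\ge0$, a continuity argument proves the claim. Note also that $\|f(0)-f_\alpha\|_\infty\le C\delta$, by \eqref{duh}.

Now fix a small $\kappa\le\kappa_0$. Choose $t_n\to+\infty$ with $e^{it_n\im\lambda}=1$, and let $f_n$ be the solution constructed with $\delta=\kappa e^{-\gamma t_n}$. Writing $\rho_n=\rho_{f_n}(t_n)$ and $\sigma_0=\re\sigma_*$, we have
\begin{equation}\label{final}
\|\rho_n-\rho-\kappa\sigma_0\|\le C\kappa^{1+\beta/2}.
\end{equation}
If $\sigma_*$ were radial, the data $f_n(0)$ would be spherically symmetric, and \eqref{final} would contradict Theorem \ref{lmr}. Hence $M_0\sigma_0=0$.

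Let $x_0\in\R^3$ and $d=\|\rho_n-M_{x_0}\rho_n\|_{L^1}$, and suppose that $d\le\kappa$. Then $|x_0|\le C$, for otherwise most of the mass of $M_{x_0}\rho_n$ would lie outside the ball $\{U\le E_2\}$. The center of mass of $M_{x_0}\rho_n$ is $x_0$. That of $\rho_n$ is $O(\kappa^{1+\beta/2})$, because $\int x\sigma_0\,dx=0$. Therefore
\[
|x_0|\le C(d+\kappa^{1+\beta/2})\le C\kappa .
\]
Comparing $\rho$ and $\sigma_0$ with their translates, we find $\|\rho-M_{x_0}\rho\|_{L^1}\le C|x_0|$ and $\|M_{x_0}\sigma_0\|_{L^1}\le C|x_0|^{\beta/2}$. Applying $I-M_{x_0}$ in \eqref{final}, we conclude that
\[
\kappa\|\sigma_0\|_{L^1}\le Cd+C\kappa^{1+\beta/2}.
\]
So if $\kappa$ was fixed small enough, there is $\theta>0$ such that $d\ge2\theta$ for all $n$ and $x_0$. If $\varrho$ is spherically symmetric about $x_0$, then $d\le2\|\rho_n-\varrho\|_{L^1}$, and the theorem follows.
\end{proof}

\begin{remark}
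For $0<k<7/2$ the model \eqref{poly} is stable when $\alpha=0$ \cite{LMR2}, and it has growing modes when $\alpha$ is large. Is there a single critical value of $\alpha>0$ which separates the two behaviors, and which degree $\ell$ becomes unstable first?
\end{remark}

\end{document}
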